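\documentclass[runningheads]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{algorithm,algpseudocode}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Cand}{\mathrm{Cand}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{Approximating Steiner Tree on Map Graphs\\ in Time $2^{O(1/\eps)}n^{O(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Approximating Steiner Tree on Map Graphs}
\institute{}
\maketitle

\begin{abstract}
Byrka, Lewandowski, Meesum, Spoerhase and Uniyal gave a PTAS for Steiner tree on map graphs. We compute a $(1+\eps)$-approximation deterministically in time $2^{O(1/\eps)}n^{O(1)}$. The same bound follows for edge-weighted planar graphs, where the published schemes take time $2^{\poly(1/\eps)}n^{O(1)}$ or $n^{O(1/\eps)}$. It matches the dependence on $\eps$ known for points in the plane, and an exponent $o(1/\eps)$ would refute Gap-ETH.

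The algorithm does not build a spanner. It rests on a contraction decomposition that cuts different faces with different precision, and on a lemma that confines the branching vertices of an optimal tree to few locations.
\end{abstract}

\section{Introduction}

In the Steiner tree problem we are given a graph and a set $R$ of terminals, and we look for a cheapest tree containing $R$. In general graphs the problem can be approximated within $\ln 4+\eps$~\cite{BGRS13} and is APX-hard~\cite{BP89}. For edge-weighted planar graphs, Borradaile, Klein and Mathieu~\cite{BKM09} found an approximation scheme with running time $2^{\poly(1/\eps)}n\log n$.

Such schemes now exist for several larger classes. Byrka et al.~\cite{BLMSU} gave one for map graphs. Kisfaludi-Bak and Marx~\cite{KM26} handle intersection graphs of similarly sized fat polygons in time $2^{O(1/\eps^{33})}n^{O(1)}$. Le~\cite{Le26} handles minor-free graphs in randomized time $n^{O(1/\eps)}$. A much better dependence on $\eps$ is known for geometric inputs. Kisfaludi-Bak, Nederlof and W\k{e}grzycki~\cite{KNW21} achieve $2^{O(1/\eps)}n^{O(1)}$ for Euclidean and rectilinear Steiner tree in the plane; see~\cite{KOSW26} for hyperbolic space. Their method relies on a randomly shifted quadtree.

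On graphs, the usual method is that of Klein~\cite{Klein08}.
\begin{enumerate}
\item \textbf{Sparsify.} Find a spanner, that is, a subgraph of cost $\Lambda\cdot\opt$ that contains a $(1+\eps)$-approximate solution.
\item \textbf{Contract.} Buy and contract edges of cost $\eps\cdot\opt$, so that the treewidth drops to $O(\Lambda/\eps)$.
\item \textbf{Solve.} Run a dynamic program, in time exponential in the treewidth.
\end{enumerate}
The factor $\Lambda$ is at least exponential in $1/\eps$ in~\cite{BKM09,BLMSU}. Pilipczuk et al.~\cite{PPSL18} made it polynomial for planar graphs. To reach the exponent $O(1/\eps)$ in this way, it would have to be an absolute constant.

\subsection{Motivation for map graphs}

The vertices of a map graph~\cite{CGP02} are regions of the plane with disjoint interiors, and two regions are adjacent if they touch. Equivalently, there is a bipartite planar \emph{witness} $W=(V\cup U,E)$, and two vertices of $V$ are adjacent when they have a common neighbour in $U$. As in~\cite{BLMSU}, all edges of the map graph have the same cost, and we assume that a witness is given. Map graphs may contain large cliques. They also capture edge-weighted planar graphs, by subdivision. Counting the vertices of a tree in place of its edges leads to the following problem.

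\begin{definition}[\cite{BLMSU}]
A \textbf{map-weighted} instance consists of a bipartite planar graph $W=(V\cup U,E)$ and terminals $R\subseteq V$. Vertices of $V$ have weight $1$ and vertices of $U$ have weight $0$. The cost $c(X)$ of a subgraph $X$ is the weight of its vertices.
\end{definition}

\subsection{Our results}

The main theorem of~\cite{BLMSU} is a PTAS for map-weighted instances. We solve them with the same dependence on $\eps$ as point sets in the plane.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that finds a $(1+\eps)$-approximate Steiner tree in an $n$-vertex map-weighted instance in time $2^{O(1/\eps)}n^{O(1)}$.
\end{theorem}

\begin{corollary}\label{cor:main}
The same holds for uniform map graphs and for planar graphs with nonnegative edge weights.
\end{corollary}

Rectilinear Steiner tree in the plane is an edge-weighted planar instance on the Hanan grid~\cite{Hanan66}. By~\cite{KNW21}, it has no $2^{o(1/\eps)}n^{O(1)}$-time scheme unless Gap-ETH fails. The same therefore holds for all three problems above.\footnote{We claim only this implication. The bibliography of~\cite{Bar26} lists a 2026 manuscript announcing that ETH is false, which would refute Gap-ETH too. We have not examined it. Our algorithm uses no hypothesis.}

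The proof starts from a subgraph whose cost does not depend on $\eps$. Let $H$ be a connected subgraph of the plane graph $W$, and let $f$ be a face of $H$. Cutting along the boundary of $f$ gives a graph $W_f$ drawn in a disc, bounded by a simple cycle $C_f$ with $\lambda_f$ edges. We call $f$ \emph{$\tau$-fat} if $\dist_{C_f}(x,y)\le\tau\cdot\dist_{W_f}(x,y)$ for all $x,y\in C_f$, where distances count edges. The next lemma adapts the strips and columns of~\cite{Klein06,BKM09}.

\begin{lemma}[Fat Mortar Graph]\label{lem:mortar}
In polynomial time one can find a connected subgraph $H\subseteq W$ containing $R$ such that $\sum_f\lambda_f\le30\cdot\opt$ and all faces are $\tau$-fat, for $\tau=28$.
\end{lemma}

This graph need not contain a good solution, so the dynamic program has to cut the solution inside the faces. We show that a cut with relative error about $2^{-a}$ can be described by $O(a^4)$ bits. A separator with $1/\eps$ faces can then afford only constant precision, but a smaller separator can afford more. Our \emph{graded} contraction decomposition (Lemma~\ref{lem:graded}) chooses the precisions so that the total error is $O(\eps)\cdot\opt$ and every separator needs $O(1/\eps+\log n)$ bits. The principle of cutting more precisely where there are fewer crossings comes from the sparsity-sensitive patching of~\cite{KNW21}. The outcome is the following object.

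\begin{definition}
A \textbf{portal system of order $t$} for a node-weighted graph $G$ is a tree in which each node $P$ has a list $\cZ_P$ of at most $2^t$ vertex sets of size at most $t$, and each terminal $r$ is assigned to a node $P_r$.

A connected graph $Y$ with a homomorphism $\varphi\colon Y\to G$ \textbf{conforms} to the system if it has a tree decomposition over this tree and a set of vertices, called \emph{pins}, such that:
\begin{enumerate}[(a)]
\item every vertex that lies in more than one bag is a pin;
\item every terminal $r$ is the image of a pin in the bag of $P_r$;
\item for every $P$, the pins in the bag of $P$ are mapped into a single set of $\cZ_P$.
\end{enumerate}
The cost of $Y$ is $\sum_{y\in V(Y)}c(\varphi(y))$.
\end{definition}

For a set $B$ of edges, $W/B$ is the instance obtained by contracting $B$ and giving the new vertices weight $0$.

\begin{lemma}[Portal System]\label{lem:system}
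For every integer $k\ge\max\{32,\log n\}$, one can compute in time $2^{O(k)}$ a set $B\subseteq E$ and a portal system of order $O(k)$ for $W/B$ such that:
\begin{enumerate}[(i)]
\item (shortness property) $|B|=O(\opt/k)$;
\item (spanning property) some graph of cost at most $(1+O(1/k))\opt$ conforms to the system.
\end{enumerate}
\end{lemma}

The last step uses the rank-based method of Bodlaender et al.~\cite{BCKN15}.

\begin{lemma}[Dynamic Program]\label{lem:dp}
Given a portal system of order $t$, one can find a Steiner tree that costs no more than any conforming graph, in time $2^{O(t)}n^{O(1)}$ per node.
\end{lemma}

Section~\ref{sec:portals} constructs the portal system. Section~\ref{sec:graded} derives Theorem~\ref{thm:main} and proves the graded contraction decomposition. The appendices contain all remaining proofs.

\section{Portal construction for map-weighted graphs}\label{sec:portals}

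\paragraph{Notations.}
We assume that $W$ is simple, connected and embedded in the sphere, and that $|R|\ge2$. The \emph{length} $|X|$ of a subgraph is its number of edges. Logarithms are binary, hidden constants are absolute, and $\kappa$ is a sufficiently large absolute constant. A \emph{$\delta$-net} of a subgraph is a set of its vertices that comes within distance $\delta$ of each of its vertices. For an integer $\delta\ge0$, a connected graph on $s$ vertices has a $\delta$-net of size $O(1+s/(\delta+1))$, taken along an Euler tour of a spanning tree.

Algorithm~\ref{alg} lists the steps, which we now explain.

\begin{algorithm}[ht]
\caption{Portal system}\label{alg}
\begin{algorithmic}[1]
\State Compute the fat mortar graph $H$ (Lemma~\ref{lem:mortar}).
\State Decompose $H$ and grade its faces (Lemma~\ref{lem:graded}).
\State Let $B$ consist of the bought faces and short paths around the ends of arcs.
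\State Compute candidate portals for every arc (Lemma~\ref{lem:tripod}).
\State For every piece, list all ways of choosing a few candidates per active arc.
\end{algorithmic}
\end{algorithm}

\paragraph{Pieces and arcs.}
The vertices of $C_f$ are the \emph{corners} of $f$. The radial graph $\Gamma$ has a node for each vertex and each face of $H$, and an edge for each corner. Each face of $\Gamma$ is bounded by a closed walk of length four and contains one edge of $H$. We call it a \emph{cell} and identify it with that edge. The faces of a subgraph of $\Gamma$ are called \emph{regions}.

A \emph{hierarchy} is a rooted tree of open regions called \emph{pieces}. Each piece $P$ has a \emph{fence} $\partial P\subseteq E(\Gamma)$. The root is the whole sphere, with an empty fence. A piece with more than one cell comes with a set $S_P$ of edges of $\Gamma$ inside it. Its children are the regions of $F_P=\partial P\cup S_P$ contained in $P$, and the fence of a child consists of the edges of $F_P$ on its boundary. A piece with one cell is a leaf, and has $F_P=\partial P$.

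A face $f$ is \emph{fresh} in $P$ if its edges lie in $P$ and it has no corner in $\partial P$. We then regard $C_f$ as an arc of $P$, the \emph{root arc} of $f$. If $f$ has corners in $\partial P$, they cut $C_f$ into paths, and those lying in $P$ are \emph{arcs} of $P$. A single corner gives an arc whose two ends coincide.

An arc of an inner piece $P$ is either an arc of a child of $P$, or is cut by $S_P$ into new arcs, its \emph{children}. The arcs of $f$ thus form a rooted tree. Let $d(A)$ be the depth of $A$ in this tree, and let $\pi(A)$ be the lowest piece that has $A$ as an arc. Every root arc has children, since every face has at least two distinct edges.

Each face will be either \emph{bought} or \emph{open}, and an open face gets an integer \emph{grade} $g(f)\ge0$. A \emph{proper arc} is a non-root arc of an open face $f$. Its \emph{precision} is
\[
a(A)=\min\{g(f)+20\,d(A),\ a^*\},\qquad\text{where } a^*=4\lceil\log k\rceil .
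\]
Note that $a(A)\ge20$. A proper arc is \emph{active} at $P$ if it is an arc of $P$ or of a child of $P$. So an arc $A$ with parent $A'$ is active exactly on the path from $\pi(A')$ to $\pi(A)$.

\begin{lemma}[Graded Contraction Decomposition]\label{lem:graded}
In polynomial time one can compute a hierarchy, the bought faces and the grades, so that:
\begin{enumerate}[(i)]
\item the hierarchy has depth $O(\log n)$, and every arc has fewer than $2^7$ children;
\item $\sum_{f\text{ bought}}\lambda_f+\sum_{f\text{ open}}2^{-g(f)/2}\lambda_f=O\bigl(\sum_f\lambda_f/k\bigr)$;
\item for every piece $P$, the sum of $a(A)^4$ over the arcs active at $P$ is $O(k)$;
\item once the boundaries of the bought faces are contracted, every $F_P$ contains $O(k)$ vertices of $H$.
\end{enumerate}
\end{lemma}

\paragraph{Buying edges.}
A proper arc $A$ of $f$ is \emph{coarse} if $a(A)<a^*$, and \emph{fine} otherwise. Put $\ell_A=\lambda_f$ for coarse arcs and $\ell_A=|A|$ for fine arcs, and let $\delta_A=2^{-a(A)}\ell_A$. The set $B$ consists of the boundaries of the bought faces and, for every proper arc $A$, the $\lfloor\delta_A\rfloor$ edges of $C_f$ on either side of each end of $A$.

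For an open face $f$, summing over its proper arcs gives
\begin{equation}\label{eq:sum}
\sum_A a(A)^2\,\delta_A=O\bigl((2^{-g(f)/2}+1/k)\,\lambda_f\bigr).
\end{equation}
Indeed, there are at most $2^{7d}$ coarse arcs of depth $d$, and each contributes $O(2^{-g(f)/2-10d}\lambda_f)$. The fine arcs of one depth are edge-disjoint, so together they contribute at most $(a^*)^2\lambda_f/k^4$. There are $O(k)$ depths.

\paragraph{Designating portals.}
We need portals close to the branching vertices of an unknown optimal tree. For edge weights, Pilipczuk et al.~\cite{PPSL18} capture a near-optimal tree by subdividing a face recursively. We locate the branching vertices by a different argument, which uses only the absence of a $K_{3,3}$ minor.

Let $s,a\ge1$ be integers, and put $\delta=\lfloor2^{-a}s\rfloor$ and $h=a+2$. An \emph{$(s,a)$-tripod} with centre $v$ consists of three paths $L_1,L_2,L_3$ that start at $v$, are otherwise disjoint, have lengths between $1$ and $s$, and satisfy
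\begin{equation}\label{eq:sep}
\dist(L_i(t),L_j)\ge(t-\delta)/h-2\qquad\text{for all $t$ and all } i\ne j .
\end{equation}
Here $L_i(t)$ is the vertex of $L_i$ reached after $t$ edges.

\begin{lemma}[Tripods]\label{lem:tripod}
Given $s$, $a$ and vertices $y_1,y_2,y_3$ of a planar graph, one can compute a set of $2^{O(a^3)}$ vertices in time $2^{O(a^3)}n^{O(1)}$ with the following property. If each leg $L_i$ of an $(s,a)$-tripod ends within distance $\delta$ of $y_i$, then its centre is within distance $O(a\delta)$ of the set.
\end{lemma}

Let $A$ be a proper arc of $f$, with $a=a(A)$. Consider each \emph{scale} $s=2^j\ell_A\le6\lambda_f$, where $j\ge0$ is an integer. The \emph{window} is all of $C_f$ if $A$ is coarse. If $A$ is fine, it is the part of $C_f$ within distance $\kappa ks$ of $A$ along $C_f$. Take a $\lfloor2^{-a}s\rfloor$-net of the window, and apply Lemma~\ref{lem:tripod} in $W_f$ to every triple of net points. Let $\Cand(A)$ be the union of the nets and the outputs, over all scales.

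A coarse arc has three scales. A fine arc has $O(k)$ scales, and then $k\le2^a$. In both cases there are $2^{O(a)}$ triples, so $|\Cand(A)|\le2^{O(a^3)}$.

\begin{proof}[of Lemma~\ref{lem:system}]
Let $K_P$ be the set of vertices of $H/B$ that contain a vertex of $F_P$. If $P$ is a leaf, add the two ends of its edge.

These sets form a tree decomposition of $H/B$. To see this, fix a vertex $x$ of $H$ and consider the pieces $P$ for which $x$ itself contributes to $K_P$. The pieces containing the point $x$ form a chain, and only the lowest of them is among these. Each of the others has $x$ on its fence, so $x$ contributes to its parent too. Hence they form a subtree. The subtrees of adjacent vertices meet at the leaf of their edge, so the property survives contraction.

The tree of the portal system is the hierarchy. Assign each terminal to any $P$ whose set $K_P$ contains it. A member of $\cZ_P$ consists of $K_P$ and, for each arc $A$ active at $P$, the images of at most $\kappa\,a(A)$ vertices of $\Cand(A)$. By Lemma~\ref{lem:graded}(iii) and (iv), these sets have size $O(k)$, and their number is $\prod_A2^{O(a(A)^4)}=2^{O(k)}$. As $n\le2^k$, everything takes time $2^{O(k)}$.

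(i) \textbf{Shortness property.} This follows from~\eqref{eq:sum}, Lemma~\ref{lem:graded}(ii) and Lemma~\ref{lem:mortar}.

(ii) \textbf{Spanning property.} This is proved in Appendix~\ref{app:span}.
\qed
\end{proof}

\section{Graded Contraction Decomposition}\label{sec:graded}

Theorem~\ref{thm:main} follows by applying Lemmas~\ref{lem:system} and~\ref{lem:dp} with $k=\lceil\kappa/\eps+\log n\rceil$, where we may assume $\eps\le1$. We obtain a Steiner tree of $W/B$ of cost at most $(1+O(1/k))\opt$. Undoing the contraction adds at most $|B|$ to the cost. The running time is $2^{O(k)}=2^{O(1/\eps)}n^{O(1)}$.

We turn to Lemma~\ref{lem:graded}. Separators bounded by a Euclidean norm go back to Gazit and Miller~\cite{GM90} and Djidjev~\cite{Dji00}. We need one with few components and bounded degree, and obtain it by the method of Lipton and Tarjan~\cite{LT79}.

\begin{lemma}\label{lem:separator}
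Let the faces of $H$ have costs $\gamma(f)\ge0$ with $\sum_f\gamma(f)^2\le1$, and let the cells have nonnegative masses. In polynomial time one can find a union $S$ of at most $13$ paths and cycles of $\Gamma$ such that the faces on $S$ cost at most $14$ in total, and each region of $S$ is a single cell or has at most half of the mass.
\end{lemma}

\begin{proof}
Give the vertices of $H$ cost $0$. We maintain a cycle $C$ of cost at most $2$ and a closed side $D$ of it with at least half of the mass. The boundary of any cell contains a first such cycle.

For a node $v$ in $D$, let $e(v)$ be the least cost of a path in $D$ from $C$ to $v$, not counting its first node. A node $v\notin C$ is \emph{on level $t$} if $e(v)-\gamma(v)<t\le e(v)$. The cost of level $t$ integrates to at most $\sum_f\gamma(f)^2$. So we can fix $t\in(0,1)$ whose level costs at most $1$. Call $v$ \emph{deep} if $e(v)-\gamma(v)\ge t$.

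Let $K$ be a component of the deep nodes, and consider the union of the cells incident with $K$. All neighbours of a deep face are deep, so each of these cells has a vertex of $H$ in $K$. A face $f$ on the boundary of the union is therefore adjacent to such a vertex, which gives $e(f)\ge t$. It is not in $K$, so it is on level $t$. The boundary thus contains a cycle $C_K$ of cost at most $1$ that separates $K$ from the outside of $D$. Its side $D_K\supseteq K$ is a proper subset of $D$, since the faces on $C_K$ are not on $C$. If some $D_K$ has more than half of the mass, we restart with $C_K$ and $D_K$.

Otherwise take a shortest-path forest for $e$, rooted at $C$. The other edges inside $D$ are dual to a spanning tree of the cells of $D$. Let $q$ be a centroid of this tree with respect to the masses. Let $S_0$ consist of $C$, the four edges of $q$ and the forest paths to its four nodes. Every region of $S_0$ other than $q$ has at most half of the mass.

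The function $e-\gamma$ does not decrease along a forest path. So the deep nodes form a suffix of each path, and the rest of the path costs at most $2$ outside $C$. Obtain $S$ from $S_0$ by deleting the deep nodes and adding $C_K$ for the at most four components $K$ that $S_0$ meets. The cost is at most $2+8+4$. Each region of $S$ lies in some $D_K$ or in a region of $S_0$.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:graded}]
Order the faces once by nonincreasing $\lambda_f$. Consider a piece $P$ with more than one cell. Let $f_1,f_2,\dots$ be its fresh faces in this order. We call $i$ the \emph{rank} of $f_i$ and write $\lambda_i=\lambda_{f_i}$. Put
\[
\theta_i=\min\{i/k^2,\ k^2/i\}^{1/4},
\]
and let $N$ be a rank that maximizes $i\,\theta_i\lambda_i$. Let $\beta(P)$ be the sum of $a(A)^4$ over the proper arcs of $P$. Let $\Phi(P)$ be $\beta(P)$ plus the number of components of $\partial P$.

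\emph{The split.} Give $f_i$ the cost $\gamma(f_i)=\theta_i/\sqrt i$. If $f$ has proper arcs in $P$, let $b_f$ be the largest $a(A)^4$ among them, and put $\gamma(f)=b_f/\sqrt{(a^*)^4\beta(P)}$. All other faces cost $0$. Then $\sum_f\gamma(f)^2=O(1)$. After scaling by a constant, we apply Lemma~\ref{lem:separator} with three different masses:
\begin{enumerate}
\item one unit on each cell of $P$;
\item $a(A)^4$ on one cell of each proper arc $A$ of $P$, and one unit on a cell incident with each component of $\partial P$;
\item one unit on one edge of each of $f_1,\dots,f_N$, if there are fresh faces.
\end{enumerate}
Let $S$ be the union of the three separators, without isolated nodes. It has cost $O(1)$, at most $39$ components, and degrees at most $78$. Let $S_P$ consist of its edges inside $P$. A fresh face $f_i$ on $S$ is bought if $i>k^2$. Otherwise it is open, with $g(f_i)=2\lceil\log(k^2/i)\rceil$.

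(i) Each child has at most half of the cells of $P$, and an arc is cut at no more than $78$ corners.

(ii) A fresh face $f_i$ on $S$ contributes at most
\[
\lambda_i\min\{1,i/k^2\}=\gamma(f_i)\cdot i\,\theta_i\lambda_i/k .
\]
So the contribution made at $P$ is $O(N\theta_N\lambda_N/k)$. We charge it to the potential
\[
\Psi(P)=\frac1k\sum_i\lambda_i\,\psi(i),\qquad\text{where }\psi(x)=\frac1{1+(k^2/x)^{1/4}} .
\]
The function $\psi$ is increasing and $\psi(3N/4)-\psi(N/2)=\Omega(\theta_N)$. A face is fresh in at most one child, and its rank there is no larger than in $P$. By the third mass, at most $N/2$ of $f_1,\dots,f_N$ are fresh in any one child. So each of the at least $N/4$ faces with rank in $[3N/4,N]$ stops being fresh or gets rank at most $N/2$. Therefore
\[
\Psi(P)-\sum_{Q\text{ child of }P}\Psi(Q)=\Omega(N\theta_N\lambda_N/k).
\]
These differences telescope, and the root has potential at most $\sum_f\lambda_f/k$.

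(iii) Each face on $S$ gains $O(1)$ new arcs. For a fresh face $f_i$ with $i\le k^2$, they satisfy $a(A)^4=O((k^2/i)^{1/4})=O(k\,\gamma(f_i))$. For a face $f$ that was already open, they satisfy $a(A)^4\le16b_f$. As $(a^*)^4=O(k)$, the sum of $a(A)^4$ over all new proper arcs is $O(k+\sqrt{k\beta(P)})$.

Let $Q$ be a child with more than one cell. It is a region of $\partial P\cup S$, and each component of this graph gives at most one component of $\partial Q$. At most $39$ of these components meet $S$. Any other one that bounds $Q$ is a component of $\partial P$, and all its incident cells lie in the same region of $S$ as $Q$. The second mass now gives
\[
\Phi(Q)\le\Phi(P)/2+O\bigl(k+\sqrt{k\,\Phi(P)}\bigr).
\]
The root has $\Phi=0$, and a leaf has $\Phi=O((a^*)^4)$. By induction, $\Phi=O(k)$ for all pieces. An arc active at $P$ is either an arc of $P$ or new, which proves (iii).

(iv) A component of $F_P$ that avoids $\partial P$ is a component of $S$. So $F_P$ has $O(k)$ components. Each of its edges at an open face is an end of an active arc, so there are $O(k)$ such edges. Deleting them leaves $O(k)$ components. In each of these, all vertices of $H$ are connected through bought faces.
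\qed
\end{proof}

\section{Conclusion}

Steiner tree on map graphs and on edge-weighted planar graphs can be approximated in time $2^{O(1/\eps)}n^{O(1)}$. The degree of the polynomial is large, because we take $k\ge\log n$. It would be interesting to make the dependence on $n$ nearly linear.

We do not obtain this running time for arbitrary node weights, or for the variant raised in~\cite{BLMSU} in which terminals may have weight $0$. There the number of edges of a tree is not bounded by its cost, so the perimeters in Lemma~\ref{lem:mortar} and the edge count in Lemma~\ref{lem:local}(a) are no longer controlled. Lemmas~\ref{lem:graded} and~\ref{lem:tripod} do not refer to node weights, and Lemma~\ref{lem:dp} allows arbitrary ones.

\appendix

\section{Proof of Lemma~\ref{lem:dp}}

Let $\mathcal A$ be a set of weighted partitions of a $t$-element set. A subset of $\mathcal A$ \emph{represents} it if, for every partition $q$, both have the same least weight of a member whose join with $q$ is a single block. Bodlaender et al.~\cite{BCKN15} compute a representing subset of size at most $2^t$ in time $|\mathcal A|\,2^{O(t)}$. They also show that representation is preserved by unions, weight shifts, inserting singletons, merging blocks, joining two sets of partitions, and projection. Projection deletes some elements and discards the partitions that lose a whole block.

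Root the tree at a node to which a terminal is assigned. For a node $P$, consider each subset $Z$ of a member of $\cZ_P$ that contains the terminals assigned to $P$. There are at most $4^t$ of them. We build a set $\mathcal A(P,Z)$ of weighted partitions of $Z$, starting from the partition into singletons with weight $0$.
\begin{enumerate}
\item For each nonempty $X\subseteq Z$ in turn, allow the blocks meeting $X$ to be merged at the price $\mathrm{st}(X)-c(X)$. Here $\mathrm{st}(X)$ is the cost of a cheapest tree containing $X$, found in time $3^tn^{O(1)}$ by the Dreyfus--Wagner recursion~\cite{DW71} with node weights.
\item For each child $Q$ in turn, take the union over all $Z'$ of the following. Project $Z'\setminus Z$ out of $\mathcal A(Q,Z')$, add $c(Z'\setminus Z)$ to the weights, and join the result with the current set.
\end{enumerate}
We pass to a representing subset after each step. At the root we add $c(Z)$ and return the cheapest entry with one block. The time is as claimed.

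The sets and trees chosen for this entry form a connected subgraph that contains all terminals, and each of its vertices has been paid for.

Conversely, let $Y$ conform. At $P$, let $Z$ be the image of the pins in the bag. Each component of $Y$ minus the pins lies in one bag, together with the pins adjacent to it. At that node, merge the image $X$ of these pins. The price is at most the cost of the component. An edge between two pins gives a merge of price $0$. A vertex of $G$ is paid for once for each maximal subtree on which it belongs to $Z$, and different payments correspond to different pins. As $Y$ is connected and has a pin at the root, no block is lost and one block remains. So the value returned is at most the cost of $Y$.
\qed

\section{Omitted proofs}

\begin{proof}[of Corollary~\ref{cor:main}]
A Steiner tree with $m$ edges in the map graph gives one of cost $m+1$ in the witness, and conversely. As $m\ge1$, it suffices to use $\eps/2$.

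For an edge-weighted planar graph, let $L$ be the cost of a $2$-approximation. We may assume $L>0$. Delete the edges heavier than $L$, and replace each edge of weight $w$ by a path with $\lfloor wn/(\eps L)\rfloor+1$ edges. After rescaling, this raises the cost of any tree by at most $\eps L$. The new graph has $O(n^2/\eps)$ vertices, and subdividing every edge once more gives a witness for it.
\qed
\end{proof}

\begin{proof}[of Lemma~\ref{lem:mortar}]
Take an optimal tree whose leaves are terminals, and root it at a terminal. Each vertex of $U$ in it has a child in $V$, so its length is at most $2\,\opt$. A $2$-approximation for unit edge lengths therefore has length at most $4\,\opt$. Cutting it open gives a disc of perimeter at most $8\,\opt$.

A \emph{chord} of a disc is a path between two distinct boundary vertices that otherwise avoids the boundary. We subdivide the disc by chords, and $H$ consists of the tree and these chords. A disc is $\tau$-fat as soon as the ends of each chord $X$ are joined by a boundary path of length at most $\tau|X|$.

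\emph{Strips.} Consider the pairs of a chord $N$ and a boundary path $S$ with the same ends and $|S|>2|N|$. Take one with $|S|$ least and, subject to that, $|N|$ least. Cut off the \emph{strip} bounded by $S\cup N$, and repeat on the rest. The perimeter falls by $|S|-|N|\ge(|S|+|N|)/3$, and the last disc is $2$-fat. So all the discs together have perimeter at most $24\,\opt$.

Let $p,q$ be the ends of a strip, and let $X$ be a path in it with no inner vertex on $S-\{p,q\}$. The choice of $S$ and $N$ gives the following.
\begin{enumerate}[(S1)]
\item If $X$ joins $x,y\in S$ with $\{x,y\}\ne\{p,q\}$ and has no inner vertex on $S$, then $|S[x,y]|\le2|X|$.
\item If $X$ joins $x,y\in N$, then $|N[x,y]|\le|X|$.
\end{enumerate}

\emph{Rungs.} A \emph{rung} is a chord of the strip from an inner vertex of $S$ to an inner vertex of $N$, or one of the trivial paths $p$ and $q$. For rungs $Q,Q'$, let $\Delta(Q,Q')$ be the distance between their ends along $S$ plus the distance between their ends along $N$. Call $Q$ \emph{good} if $|Q|\le|Q'|+\Delta(Q,Q')/8$ for every rung $Q'$. Call $Q,Q'$ \emph{far} if $\Delta(Q,Q')>4(|Q|+|Q'|)$.

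Choose a maximal family of pairwise far good rungs that includes $p$ and $q$. One shortest rung for each pair of ends suffices for this computation. Two rungs that share a vertex outside $S$ have $\Delta\le3(|Q|+|Q'|)$, by (S1) and (S2). So the chosen rungs can meet only on $S$, and they cut the strip into discs. As consecutive rungs are far, the total perimeter grows by a factor of at most $5/4$. This gives the bound $30\,\opt$.

\emph{Fatness.} Let $X$ be a chord, with ends $x$ and $y$, of the disc between consecutive chosen rungs $Q_1,Q_2$. If both ends are on $S$ or both are on $N$, we use (S1) or (S2).

Suppose that $X$ is a rung. A rung $Q^*$ minimizing $|Q^*|+\Delta(Q^*,X)/8$ is good, by the triangle inequality. It has $|Q^*|\le|X|$ and $\Delta(Q^*,X)\le8|X|$. Some chosen rung $Q$ is not far from $Q^*$, so
\[
\Delta(Q,Q^*)\le4(|Q|+|Q^*|)\le8|Q^*|+\Delta(Q,Q^*)/2 .
\]
Hence $\Delta(Q,X)\le24|X|$. The rung $Q_i$ on the same side of $X$ as $Q$ also has $\Delta(Q_i,X)\le24|X|$. As it is good, $|Q_i|\le4|X|$. The boundary path through $Q_i$ thus has length at most $28|X|$.

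In the remaining cases we may assume that $x$ is an inner vertex of $Q_1$. It splits $Q_1$ into a part $Q^S$ ending on $S$ and a part $Q^N$ ending on $N$.
\begin{itemize}
\item Let $y$ be an inner vertex of $S$, at distance $\sigma$ from $Q_1$ along $S$. By (S1), $\sigma\le2(|Q^S|+|X|)$. Comparing $Q_1$ with the rung $X\cup Q^N$ gives $|Q^S|\le|X|+\sigma/8$. So $|Q^S|+\sigma\le8|X|$. An inner vertex $y$ of $N$ is treated in the same way, using (S2).
\item If $y$ is an inner vertex of $Q_1$, then $|Q_1[x,y]|\le|X|$ because $Q_1$ is good.
\item Otherwise $y$ is an inner vertex of $Q_2$, or $Q_2$ is the trivial path $y$. By (S1) and (S2), $\Delta(Q_1,Q_2)\le2(|Q_1|+|Q_2|)+3|X|$. Since the two rungs are far, the whole perimeter is less than $8|X|$. \qed
\end{itemize}
\end{proof}

\begin{proof}[of Lemma~\ref{lem:tripod}]
We use a branching procedure on triples $(y_1,y_2,y_3)$, run to depth $\kappa a^2$. A call outputs its three vertices. It then tries all radii $r_1,r_2,r_3$, each being $0$ or a power of two in $(\delta,s]$. There are $O(a^3)$ choices. Let $B_i$ be the ball of radius $\delta+r_i$ around $y_i$, and skip the choice unless the three balls are disjoint.

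A \emph{connector} is a connected subgraph with at most $3s$ vertices that avoids the balls and has a neighbour in each of them. Greedily take a maximal family of disjoint connectors. This takes polynomial time, since a smallest connector is a union of three shortest paths. The family has at most two members, because three would form a $K_{3,3}$ minor with the balls. Take a $\delta$-net of size $O(2^a)$ in each member. For each net point $z$ and each $i$, recurse with $y_i$ replaced by $z$. The branching factor is $2^{O(a)}$, so the size and the time are as claimed.

Fix a tripod with centre $v$. We follow a branch on which each $y_i$ is within distance $\delta$ of a vertex $L_i(t_i)$. Initially $t_i=|L_i|$. If some $t_i\le20h\delta$, then $y_i$ is within $O(a\delta)$ of $v$ and we are done. Otherwise choose the radii as follows.
\begin{itemize}
\item If $t_i\le20h$, then $\delta=0$ and $t_i\ge1$. Take $r_i=0$, so that $B_i=\{L_i(t_i)\}$.
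\item If $t_i>20h$, let $r_i$ be the power of two in $(t_i/(16h),t_i/(8h)]$. Then $B_i$ lies within distance $2\delta+r_i<t_i/(4h)$ of $L_i(t_i)$. By~\eqref{eq:sep}, this vertex is at distance more than $t_i/(2h)$ from the other legs.
\end{itemize}
In both cases $B_i$ avoids the other legs, and it avoids $B_j$ whenever $j\neq i$ and $t_j\le t_i$. So the balls are disjoint and miss $v$. Also, $B_i$ contains $L_i(t_i-r_i)$.

The parts of the legs before they first enter their balls form a connector. By maximality it meets a member of the family, at some $L_i(t)$ with $t<t_i-r_i$. We follow the branch that replaces $y_i$ by a net point within distance $\delta$ of $L_i(t)$, and set $t_i=t$.

Each step decreases some $t_i$. While $t_i>20h$, it is multiplied by at most $1-1/(16h)$. As $s<2^a(\delta+1)$, we finish after $O(ha)=O(a^2)$ steps.
\qed
\end{proof}

\section{Proof of the spanning property}\label{app:span}

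Let $T$ be an optimal Steiner tree of $W/B$ whose leaves are terminals. Its cost is at most $\opt$. Its edges strictly inside a face $f$ form a forest $T_f\subseteq W_f$ with all leaves on $C_f$. Distances in this section are measured in $W_f$.

The \emph{skeleton} of $f$ is obtained from $T_f$ in two steps. First give every edge ending on $C_f$ its own leaf there. Then split each vertex of degree above three into vertices of degree three, joined by edges of length $0$, keeping the drawing plane. The vertices of degree three are \emph{forks}. Leaves and forks are \emph{key vertices}, and the paths between consecutive key vertices are \emph{wires}. Each fork divides its tree into three \emph{branches}.

A \emph{bead} is a component of the graph formed by the vertices of $C_f$ and its edges in $B$. A bead is mapped to one vertex of $W/B$, and $T$ has no cycle. So each tree of the skeleton has at most one leaf on each bead. In particular, $T_f$ is empty if $f$ is bought. From now on $f$ is open.

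\begin{lemma}[Local Optimality]\label{lem:local}
\begin{enumerate}[(a)]
\item A cycle $Z$ of $W_f$ has at most $3|Z|$ edges of $T_f$ strictly inside it. In particular, $|T_f|\le3\lambda_f$.
\item If the skeleton path between $y$ and $y'$ contains a subpath of length $\ell$ of a wire, then $\dist(y,y')\ge\ell-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Replacing the part of $T$ inside $Z$ by $Z$ gives a feasible solution. So at most $|Z|/2$ vertices of $T$ strictly inside $Z$ belong to $V$. Root the trees of this part on $Z$. Every inner vertex in $U$ has a child in $V$, so there are at most $|Z|$ of them. Together with the vertices on $Z$, the forest has at most $3|Z|$ vertices.

(b) Deleting the interior of the subpath saves at least $(\ell-2)/2$. A shortest path from $y$ to $y'$ reconnects the tree at cost at most $\dist(y,y')/2$.
\qed
\end{proof}

\paragraph{Cuts.}
Let $A$ be a proper arc of $f$. Let $\In(A)$ be the set of leaves whose bead lies in the interior of $A$, and $\Out(A)$ the set of leaves whose bead is disjoint from $A$. All other leaves lie on the beads of the ends of $A$. Among the sets of key vertices that contain $\In(A)$ and avoid $\Out(A)$, let $I_A$ be one that is left by the fewest wires and, subject to that, is smallest. These wires are the \emph{cut wires} of $A$, and their ends in $I_A$ are their \emph{inner ends}. For the root arc, $I_A$ consists of all key vertices.

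These sets follow the tree of arcs. If $A$ is a child of a proper arc $A'$, then $I_A\cap I_{A'}$ is admissible for $A$ and $I_A\cup I_{A'}$ is admissible for $A'$. Submodularity of the cut function gives $I_A\subseteq I_{A'}$. If $A$ and $A'$ are edge-disjoint, then $\In(A)\subseteq\Out(A')$ and vice versa. So $I_A\setminus I_{A'}$ and $I_{A'}\setminus I_A$ are admissible, and posimodularity gives $I_A\cap I_{A'}=\emptyset$.

Call $A$ \emph{crowded} if the skeleton has five disjoint leaf-to-leaf paths that start in $\In(A)$ and are longer than $2^{a(A)}\ell_A$. By Lemma~\ref{lem:local}(a), only fine arcs can be crowded. An arc is \emph{retained} if neither it nor any of its ancestors is crowded.

\begin{lemma}\label{lem:crowded}
The maximal crowded arcs of $f$ have total length $O(\lambda_f/k)$.
\end{lemma}

\begin{proof}
These arcs are edge-disjoint. Consider those with length in $[\ell,2\ell)$, and put $\rho=k^4\ell$. Working upwards from the leaves, delete $O(\lambda_f/\rho)$ edges of the skeleton so that every remaining subtree has length at most $\rho$. Next, at each fork that has one of these edges in all three branches, delete its three edges. This multiplies the number of deleted edges by at most four. Now every subtree containing a leaf is incident with at most two deleted edges.

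Each of the five paths of a crowded arc leaves its first subtree by a deleted edge. So the interior of the arc touches at least three of the $O(\lambda_f/\rho)$ subtrees incident with deleted edges. The touching relation is a simple bipartite planar graph. By Euler's formula, there are $O(\lambda_f/\rho)$ such arcs, of total length $O(\lambda_f/k^4)$. Finally, sum over the $O(\log n)=O(k)$ powers of two $\ell$.
\qed
\end{proof}

\begin{lemma}\label{lem:few}
A retained proper arc $A$ has $O(a(A))$ cut wires.
\end{lemma}

\begin{proof}
By Menger's theorem, there are as many wire-disjoint paths from $\In(A)$ to $\Out(A)$ as there are cut wires. They are vertex-disjoint, since all degrees are at most three. All but four have length at most $2^{a(A)}\ell_A=4^{a(A)}\delta_A$.

Let $Q$ be one of the paths. By fatness, its ends are joined by a path $J_Q\subseteq C_f$ of length at most $\tau|Q|$. This path passes through an end $p$ of $A$, and neither of its ends is on the bead of $p$. Hence $|J_Q|>\delta_A$, and so $|Q|>\delta_A/\tau$. Apart from four paths, the lengths therefore fall into $O(a(A))$ ranges $[\rho,2\rho)$.

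Fix $p$ and $\rho$. If $\lambda_f\le8\tau\rho$, Lemma~\ref{lem:local}(a) allows only $O(1)$ paths. Otherwise all the $J_Q$ lie in one half of $C_f$. The paths are disjoint curves with ends on both sides of $p$, so they are nested. For the outermost one, $Q\cup J_Q$ is a cycle of length $O(\rho)$ that has the edges of all the others strictly inside. Again Lemma~\ref{lem:local}(a) allows only $O(1)$ paths.
\qed
\end{proof}

\begin{lemma}\label{lem:near}
For every retained proper arc $A$ of $f$ and every inner end $v$ of a cut wire of $A$, one can choose $z(A,v)\in\Cand(A)$ so that, summing over all these arcs and cut wires,
\[
\sum\dist(v,z(A,v))=O\bigl((2^{-g(f)/2}+1/k)\,\lambda_f\bigr).
\]
\end{lemma}

\begin{proof}
\emph{Legs.} From a fork $v$, start along each of its three wires, and at every later fork enter the shorter of the two branches ahead. This gives three \emph{legs} ending at leaves. For each leg, add up the lengths of its first two wires and of the branch that it enters next, as far as these exist. Let $s(v)$ be the total over the three legs. Then $s(v)\le|T_f|\le3\lambda_f$, and every leg has length at most $s(v)$. For a leaf, put $s(v)=0$.

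The branch entered after two wires is a shortest of all three branches at that fork, because the branch behind contains the one rejected at the previous fork. The shortest branches of all forks have total length at most $|T_f|\log|T_f|$. Indeed, if each tree is rooted at a leaf, an edge of length one lies in the shorter child branch of at most $\log|T_f|$ forks. Each wire and each fork is used by $O(1)$ of the values $s(v)$. Hence
\begin{equation}\label{eq:s}
\sum_vs(v)=O(\lambda_f\log n)=O(k\lambda_f).
\end{equation}

For all $s\ge s(v)$ and $a\ge1$, the legs form an $(s,a)$-tripod in $W_f$. They are disjoint apart from $v$, since $T_f$ is a forest. After the first two wires, the branch being entered at least halves with each wire. So all but the last $\delta$ edges of a leg lie on its first $h=a+2$ wires. Among its first $t$ edges, at least $(t-\delta)/h$ therefore lie on one wire. Now~\eqref{eq:sep} follows from Lemma~\ref{lem:local}(b).

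\emph{Inner ends are close to $A$.} If an inner end $v$ is a leaf, then $v\in\In(A)$ by the minimality of $I_A$. Suppose that it is a fork. Let $J$ be the tree formed by the wires that are connected to $v$ within $I_A$. Two branches at $v$ contain leaves of $J$ in $\In(A)$. Otherwise we could remove from $I_A$ the vertex $v$ and the parts of $J$ in the branches without such leaves. This would destroy at least one cut wire and create at most one.

So $v$ lies on the subtree $J'$ of $J$ spanned by the leaves in $\In(A)$. By Lemma~\ref{lem:local}(b), every wire of $J'$ has length at most $|A|+2$. If a fork has degree two in $J'$, its third branch contains a cut wire or a leaf on the bead of an end of $A$. These branches are disjoint, so there are $O(a(A))$ such forks by Lemma~\ref{lem:few}. Walk from $v$ in $J'$, always turning towards fewer leaves. We reach $A$ after $O(a(A)+\log n)$ wires. Thus $\dist(v,A)=O(k|A|)$.

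\emph{Choosing the portal.} Let $a=a(A)$, and let $s$ be the smallest scale of $A$ with $s\ge s(v)$. Then $s\le\ell_A+2s(v)$. If $v$ is a leaf, it lies in the window and is close to its net. If $v$ is a fork, its legs end within distance $O(ks)$ of $A$. By fatness they end in the window, and Lemma~\ref{lem:tripod} applies. In both cases some $z(A,v)\in\Cand(A)$ satisfies
\[
\dist(v,z(A,v))=O\bigl(a\,2^{-a}(\ell_A+s(v))\bigr).
\]
For a coarse arc, $s(v)\le3\ell_A$. By Lemma~\ref{lem:few}, the total is therefore $O(\sum_Aa(A)^2\delta_A)$ plus the terms with $s(v)$ for fine arcs. The first part is bounded by~\eqref{eq:sum}. For the second, the sets $I_A$ of one depth are disjoint, and there are $O(k)$ depths. By~\eqref{eq:s}, these terms add up to $O(k\cdot a^*k^{-4}\cdot k\lambda_f)=O(\lambda_f/k)$.
\qed
\end{proof}

\begin{proof}[of the spanning property]
We build the conforming graph $Y$ in three steps. For the moment we allow \emph{null edges}, whose ends have the same image in $W/B$.

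\emph{Step 1: the mortar graph.} Take the vertices and edges of $T$ in $H/B$, and add the images of all maximal crowded arcs. Each of these vertices $x$ is a pin, and goes into all bags $P$ with $x\in K_P$.

\emph{Step 2: the wires.} Add the skeleton of every open face. The \emph{home} of a key vertex $v$ is the lowest retained arc $A$ with $v\in I_A$. We put $v$ into the bag $\pi(A)$.

Consider a wire from $u$ to $v$, and the path $A_0,\dots,A_q$ in the tree of arcs from the home of $u$ to the home of $v$. Each step of this path passes between an arc $A$ and its parent, and the wire is a cut wire of $A$. Its inner end is $u$ while the path ascends, and $v$ while it descends. For each step, in order, insert a \emph{detour} into the wire at the inner end: go along a shortest path to the portal chosen in Lemma~\ref{lem:near}, and return. A trivial detour consists of two null edges. The wire becomes a longer path of $Y$.

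The turning point of the detour for $A$ is a pin, and goes into all bags at which $A$ is active. These $q$ pins divide the path into $q+1$ stretches, which go into the bags $\pi(A_0),\dots,\pi(A_q)$.

\emph{Step 3: the leaves.} For each maximal crowded arc $A'$ with parent $A$, put a private copy of $A'$ into the bag $\pi(A)$. Join one end of the copy by a null edge to the corresponding vertex from Step~1, which lies in $K_{\pi(A)}$.

Now let $v$ be a leaf with home $A$ and image $x$. If $v\in\In(A')$ for a crowded child $A'$ of $A$, join $v$ by a null edge to its position on the private copy of $A'$. Otherwise join $v$ to $x$ by a null edge. For this we need $x\in K_{\pi(A)}$. The bead of $v$ meets $A$, because $v\in I_A$. If $A$ has no children, then $\pi(A)$ is a leaf and $x$ is an end of its edge. Otherwise the bead meets a child $A'$ of $A$. We have $v\notin\In(A')$, by assumption if $A'$ is crowded and by the choice of the home if it is not. So the bead contains an end of $A'$, which lies on $F_{\pi(A)}$.

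\emph{Conformity.} The graph is connected, because $T$ is connected and every vertex of a private copy is connected to its original. The bags form a tree decomposition in which only pins lie in several bags. Each terminal $r$ is a pin in the bag $P_r$. A pin in the bag $P$ is mapped to $K_P$ or to a portal $z(A,v)$ with $A$ active at $P$. By Lemma~\ref{lem:few}, all these images lie in one member of $\cZ_P$.

Finally, contract the null edges. A merged vertex inherits the bags of its constituents, and is a pin if one of them is. Adjacent non-pins lie in the same single bag. So every bag of a merged pin already contained a pin with the same image, and the resulting graph $Y$ conforms.

\emph{Cost.} Without the detours and the crowded arcs, the construction would return $T$. A detour to a portal at distance $d$ adds at most $2d$ vertices. A maximal crowded arc $A'$ adds at most $2(|A'|+1)$ vertices. Every vertex has weight at most $1$. By Lemmas~\ref{lem:crowded} and~\ref{lem:near}, the cost of $Y$ is at most
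\[
\opt+O\Bigl(\sum_{f\text{ open}}(2^{-g(f)/2}+1/k)\,\lambda_f\Bigr).
\]
By Lemma~\ref{lem:graded}(ii) and Lemma~\ref{lem:mortar}, this is $(1+O(1/k))\opt$.
\qed
\end{proof}

\end{document}
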